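\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CZ}{\mu_{\mathrm{CZ}}}
\newcommand{\uu}{\mathsf u}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}

\title{An integral contact McKay correspondence\\ for links of quotient singularities}
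\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, over $\Z$, the $S^1$-equivariant contact homology of the link $S^{2n-1}/G$ of every isolated quotient singularity. Up to degree shifts given by ages, it is the cyclic homology of the group ring $\Z[G]$. For $G\subset\SU(2)$ its ranks are those found by Digiosia and Nelson, and its torsion separates the simple singularities that the ranks do not. We deduce that the contact link determines the singularity. We also prove that, unless $G$ is cyclic, every Reeb flow on the link has infinitely many simple closed orbits. No convexity or nondegeneracy is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\ge2$, and let $G\subset\U(n)$ be a finite group acting freely on the unit sphere. The variety $\C^n/G$ is smooth away from the origin, and every isolated quotient singularity has this form. Its link is $Y_G=S^{2n-1}/G$, with the cooriented contact structure $\xi_G$ inherited from the sphere. Free homotopy classes of loops in $Y_G$ correspond to conjugacy classes $[g]$ of $G$. We write $m$ for their number.

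The nontrivial subgroups of $\SU(2)$ give the simple singularities of Table \ref{table:ade}. For these, the McKay correspondence \cite{McK} shows that $m$ is the rank of the cohomology of the minimal resolution. Digiosia and Nelson \cite[Theorem 1.2]{DN} found the same number in the cylindrical contact homology of the link:
\begin{equation}\label{eq:DN}
CH_k(Y_G;\Q)\cong\begin{cases}\Q^{m-1}&k=0,\\ \Q^m&k\ge2\text{ even},\\0&\text{otherwise.}\end{cases}
\end{equation}
Their group is a direct limit over a particular sequence of contact forms, and their proof treats the types $A$, $D$, $E$ in turn.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|c|}\hline
Type&$A_k$&$D_k$, $k\ge4$&$E_6$&$E_7$&$E_8$\\\hline
$m$&$k+1$&$k+1$&$7$&$8$&$9$\\\hline
$|G|$&$k+1$&$4k-8$&$24$&$48$&$120$\\\hline
\end{tabular}
\caption{The simple singularities.}\label{table:ade}
\end{table}

The answer \eqref{eq:DN} depends only on $m$, so it does not distinguish $A_8$, $D_8$ and $E_8$. We show that it is the rational part of an integral statement about a contact invariant. That statement holds for all $n$ and $G$, and its proof uses no classification of the groups.

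\subsection{Definitions and overview of equivariant contact homology}

Let $(Y,\xi)$ be a closed cooriented contact manifold of dimension $2n-1$, with $c_1(\xi)$ torsion and $H^1(Y;\Z)=0$. A power of $\det_\C\xi$ then has a trivialization, unique up to homotopy. It gives each nondegenerate Reeb orbit a rational Conley--Zehnder index, and a \emph{degree} $|\gamma|=\CZ(\gamma)+n-3$.

Suppose that $\xi$ has a nondegenerate contact form whose contractible orbits all have degree at least $2$. Bourgeois and Oancea \cite[\S4.1.2]{BO} showed that positive $S^1$-equivariant symplectic homology can then be defined in the symplectization of $Y$, without a filling, and that it is an invariant of $(Y,\xi)$. See also \cite[Proposition 9.17]{CO}. (The hypothesis $c_1(\xi)=0$ in \cite{BO} can be weakened to torsion $c_1$ at the cost of a rational grading.) We take integer coefficients, shift the grading by $n-3$, and call the result the \emph{equivariant contact homology} $CH^{S^1}_*(Y,\xi)$. Its nonequivariant version is written $NCH_*(Y,\xi)$. Both split over free homotopy classes. We recall the chain complexes in Section \ref{ss:complexes}.

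This is the integral lift of cylindrical contact homology. Over $\Q$ the two theories agree under the transversality hypotheses of \cite{BO}. If all good orbits below some action have even degree, as for the forms in \cite{DN}, then below that action both theories are spanned over $\Q$ by those orbits; see \cite{Gu}. Hutchings and Nelson \cite{HN} construct a parallel lift for hypertight forms. Simply taking the classical complex over $\Z$ does not give an invariant, by an example of Chanda \cite{Ch}.

\subsection{Main results and relation to earlier work}

Write the eigenvalues of $g\in G$ as $e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_n}$ with $\theta_j\in(0,1]$, and put
\[
\alpha(g)=\theta_1+\dots+\theta_n .
\]
This is the age of $g$ if $g\ne1$, and $\alpha(1)=n$. Let $Z_g\subset G$ be the centralizer of $g$, and define the one-dimensional compact Lie group
\[
\Lambda_g=(Z_g\times\R)/\langle(g^{-1},1)\rangle .
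\]
It is an extension $1\to Z_g\to\Lambda_g\to S^1\to1$.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $G\subset\U(n)$ be a finite group acting freely on $S^{2n-1}$. For every $g\in G$,
\begin{align*}
CH^{S^1}_k(Y_G,\xi_G,[g])&\cong H_{k+2-2\alpha(g)}(B\Lambda_g;\Z),\\
NCH_k(Y_G,\xi_G,[g])&\cong H_{k+2-2\alpha(g)}(BZ_g;\Z).
\end{align*}
Consequently, after shifting the summand of each class $[g]$ by $2\alpha(g)-2$,
\[
CH^{S^1}_*(Y_G,\xi_G)\cong HC_*(\Z[G]),\qquad NCH_*(Y_G,\xi_G)\cong HH_*(\Z[G]),
\]
the cyclic and Hochschild homology of the group ring.
\end{theorem}

\begin{corollary}\label{cor:structure}
\begin{enumerate}[(a)]
\item For $j\ge0$, the group $CH^{S^1}_k(Y_G,\xi_G,[g])$ is $\Z$ when $k=2\alpha(g)-2+2j$ and is finite when $k=2\alpha(g)-1+2j$. It vanishes in all other degrees.
\item The torsion subgroup of $CH^{S^1}_*(Y_G,\xi_G)$ has exponent exactly $|G|$.
\item For the link of the $E_8$ singularity and $j\ge0$,
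\[
CH^{S^1}_{2j+1}\cong(\Z/2)^{3j+3}\oplus(\Z/30)^{\lceil j/2\rceil}\oplus(\Z/120)^{\lfloor j/2\rfloor}.
\]
\end{enumerate}
\end{corollary}

If $G\subset\SU(2)$, then $\alpha(g)=1$ for $g\ne1$ and $\alpha(1)=2$. Thus (a) gives the ranks \eqref{eq:DN}. By (b) and Table \ref{table:ade}, the integral groups distinguish all the simple singularities. Keeping track of the homotopy classes gives a general classification.

\begin{theorem}\label{thm:class}
Let $G,G'\subset\U(n)$ be finite groups acting freely on $S^{2n-1}$. There is a coorientation-preserving contactomorphism $(Y_G,\xi_G)\to(Y_{G'},\xi_{G'})$ if and only if $G$ and $G'$ are conjugate in $\U(n)$.
\end{theorem}

The distinction between type $A$ and types $D$, $E$ has a dynamical meaning, which also persists in all dimensions.

\begin{theorem}\label{thm:infinite}
If $G$ is not cyclic, every contact form on $(Y_G,\xi_G)$ has infinitely many simple closed Reeb orbits.
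\end{theorem}

This is sharp. A cyclic group preserves an irrational ellipsoid, whose quotient has exactly $n$ simple orbits.

\begin{remark}
The rational ranks in higher dimensions are not new. For $G\subset\SU(n)$ they appear in the work of McLean and Ritter \cite{MR} on crepant resolutions, and for Gorenstein lens spaces in that of Abreu, Macarini and Moreira \cite{AMM}. The latter use the degrees in each homotopy class to obstruct contactomorphisms in examples, and Theorem \ref{thm:class} continues that idea. Gironella and Zhou \cite{GZ} define nonequivariant symplectic cohomology of the orbifold $\C^n/G$ over any ring, and prove that it vanishes exactly when $|G|$ is invertible. This detects the presence of torsion. We know of no earlier determination of the integral groups in Theorem \ref{thm:main}. We make no claim about the invariance of the classical cylindrical complex itself.
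\end{remark}

\begin{remark}
For $n=2$, Theorem \ref{thm:infinite} follows from the theorems of Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CHHL1,CHHL2}. For dynamically convex forms it can be read off from \c{C}ineli, Ginzburg and G\"urel \cite[Corollary D]{CGG1}. What is new is that no hypothesis on the form is needed when $n\ge3$. For comparison, without such hypotheses it is not known that a Reeb flow on the standard $S^5$ has a second simple closed orbit; see \cite{CGG1}.
\end{remark}

\subsection{Structure of the proofs}

In Section \ref{s:setup} we lift loops in the class $[g]$ to $g$-twisted loops in $\C^n$. The group $\Lambda_g$ acts on these, and we attach a Floer complex to a manifold $E$ with a $\Lambda_g$-action. When $E$ is a sphere on which $\Lambda_g$ acts through $S^1$, the positive part of this complex computes contact homology.

In Section \ref{s:filtered} we first take $E$ free. We can then deform to a quadratic Hamiltonian, and the positive homology is read off from an exact sequence. Next we show that the two kinds of $E$ give the same positive homology. Borel constructions of this kind go back to \cite{SS,BO}. Cant, Kilgore and Zhang \cite{CKZ} use one for $\Z/p$ acting on untwisted loops to prove orderability of quotients. Section \ref{s:limits} passes to the limit, and proves Theorem \ref{thm:main}, Corollary \ref{cor:structure} and Theorem \ref{thm:class}.

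Section \ref{s:dynamics} proves Theorem \ref{thm:infinite}, and does not depend on Theorem \ref{thm:main}. As in \cite{Sh,CGG1}, we combine the Smith inequality with a bound on the length of bars. In place of an index hypothesis, we use the equality case of the Smith inequality together with the action of $G$.

\section{Geometric setup and twisted dynamics}\label{s:setup}

Put $\rho=\pi|z|^2$ and $\lambda_0=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$. We use the convention $\iota_{X_H}d\lambda_0=-dH$, so that $\rho$ generates $z\mapsto e^{2\pi it}z$. The symplectization of $Y_G$ is $(\C^n\setminus0)/G$. Contact forms for $\xi_G$ correspond to $G$-invariant star-shaped domains $W=\{\rho_W\le1\}$, where $\rho_W$ is homogeneous of degree two. Through Section \ref{ss:limit} we fix $g\in G$ and write $Z$, $\Lambda$, $\alpha$ for $Z_g$, $\Lambda_g$, $\alpha(g)$.

\subsection{Twisted loops and their degrees}

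Let
\[
\mathcal L=\{x:\R\to\C^n\mid x(t+1)=gx(t)\},\qquad([h,\tau]\cdot x)(t)=hx(t+\tau).
\]
This defines an action of $\Lambda$ on $\mathcal L$, and $Z$ acts freely on $\mathcal L\setminus\{0\}$. Loops in $(\C^n\setminus0)/G$ in the class $[g]$ are the $Z$-orbits of elements of $\mathcal L$ that avoid the origin.

For a Hamiltonian with $H_{t+1}=g_*H_t$, an \emph{orbit} means a trajectory $x\in\mathcal L$. Its action is $\A(x)=\int_0^1(x^*\lambda_0-H_t(x)\,dt)$. Let $g^t$ be the unitary matrix acting by $e^{2\pi i\theta_jt}$ on the corresponding eigenspace of $g$. If $\Phi_t$ is the linearized flow along a nondegenerate orbit, its degree is
\[
|x|=\CZ(g^{-t}\Phi_t)+2\alpha+n-3 .
\]
The term $2\alpha$ compares the frame $g^t$ with the $G$-invariant trivialization $(dz_1\wedge\dots\wedge dz_n)^{\otimes|G|}$, so this is the grading of the introduction.

A \emph{slope} is a positive number $a\notin\frac1{|G|}\Z$. The only orbit of $a\rho$ is the origin, and it has degree
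\begin{equation}\label{eq:d}
d(a)=2\alpha-3+2\sum_{j=1}^n\big(\lfloor a-\theta_j\rfloor+1\big).
\end{equation}
Fix $0<\varepsilon<1/|G|$. Then $d(\varepsilon)=2\alpha-3$, and $d(a)\to\infty$ as $a\to\infty$. For a slope $a>\varepsilon$ let $H_a=f_a(\rho)$, where $f_a$ is convex, $f_a(\rho)=\varepsilon\rho$ for $\rho\le1$, and $f_a'=a$ for large $\rho$.

\begin{lemma}\label{lem:orbits}
The orbits of $H_a$ are the origin, which has action $0$ and degree $2\alpha-3$, and the curves $e^{2\pi ibt}z$ with $z\ne0$, $b=f_a'(\rho(z))$ and $gz=e^{2\pi ib}z$. The latter have action at least $1/|G|-\varepsilon$. If $b'<b$ is a slope, then after a small nondegenerate perturbation the nearby orbits have degree at least $d(b')$.
\end{lemma}

\begin{proof}
The list of orbits is immediate, and $b\ge1/|G|$. The action is $\rho f_a'-f_a$, which vanishes for $\rho\le1$ and has derivative $\rho f_a''\ge f_a''$ for $\rho\ge1$. So it is at least $b-\varepsilon$. Along the orbit, the Hessian of $H_a$ is $2\pi b\,\mathrm{Id}+f_a''\,d\rho\otimes d\rho$. After a small perturbation it still exceeds the Hessian of $b'\rho$. The last claim follows from monotonicity of the Conley--Zehnder index.
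\end{proof}

\subsection{Floer complexes with parameters}\label{ss:complexes}

A \emph{parameter space} is a closed $\Lambda$-manifold $E$ of one of two kinds. Either the action is free, or $E=S^{2N+1}\subset\C^{N+1}$ and $[h,\tau]$ acts by $e^{2\pi i\tau}$. In both cases $E/\Lambda$ is a manifold. Choose an invariant vector field $v$ on $E$ that projects to an upward Morse--Smale pseudo-gradient on $E/\Lambda$ and vanishes over its zeros. On $S^{2N+1}$ we use the gradient of $\sum j|w_j|^2$. For a zero $e$ of $v$, let $\ind(e)$ be the Morse index of its image.

\emph{Floer data of slope $a$} consist of Hamiltonians and compatible almost complex structures $(H,J)_{e,t}$ on $\C^n$, for $e\in E$ and $t\in\R$, such that
\[
(H,J)_{[h,\tau]e,\,t}=h_*(H,J)_{e,\,t+\tau}.
\]
They are required to be constant along $v$ near its zeros, and to equal $(a\rho+\mathrm{const},i)$ outside a compact set. Over $S^{2N+1}$ we take them $G$-invariant.

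A \emph{generator} is a $\Lambda$-orbit of pairs $(e,x)$, where $v(e)=0$ and $x$ is an orbit of $H_e$, assumed nondegenerate. It has degree $|x|+\ind(e)$. A \emph{solution} is a pair $(\eta,u)$, where $\eta$ is a flow line of $v$ and $u:\R^2\to\C^n$ is a finite energy map with
\[
u(s,t+1)=gu(s,t),\qquad\partial_su+J_{\eta(s),t}\big(\partial_tu-X_{H_{\eta(s),t}}\big)=0 .
\]
Its index is the degree at $s=+\infty$ minus the degree at $s=-\infty$. The differential goes from the positive end to the negative end, and counts solutions of index one modulo $\Lambda$ and translation in $s$. Signs are defined as usual, by the determinant lines of operators on a disc capping $x$ in the frame $g^t$. The group $\Lambda$ acts on these lines, because $Z$ is unitary and commutes with $g^t$.

If $E$ is free, this is the Floer complex of a family over $E/\Lambda$, and the standard theory applies as in \cite{SS,Hu,BO}. Generic data are regular, and by continuation the homology $HF_*(E,a)$ depends only on $E$ and $a$.

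We say that the data are \emph{close to $H_a$} if they are a small perturbation of $(H_a,i)$ supported in $\{\rho>1\}$, with $H_a$ perturbed only near its nonconstant orbits.

\begin{lemma}\label{lem:origin}
For data sufficiently close to $H_a$, every solution whose positive end is at the origin has $u\equiv0$.
\end{lemma}

\begin{proof}
Flow lines of $v$ have bounded length. Hence the energy of $u$ is at most $\A(x_+)-\A(x_-)+\delta$, where $\delta\to0$ with the size of the perturbation. By Lemma \ref{lem:orbits}, $x_+=0$ forces $x_-=0$, and the energy is at most $\delta$.

Suppose that such solutions leave $\{\rho<1\}$ for a sequence of perturbations tending to zero. Suitable translates then converge to a solution of zero energy that meets $\{\rho=1\}$. This is an orbit of $H_a$ through $\{\rho=1\}$, and there is none. So $u$ stays in $\{\rho<1\}$. There the equation does not involve $\eta$, so the energy is $\A(x_+)-\A(x_-)=0$.
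\end{proof}

The solutions $(\eta,0)$ are regular, since the linearized Floer operator at $u\equiv0$ is invertible. Every other solution has a nonconstant orbit at its positive end. Near that end it descends to the manifold $(\C^n\setminus0)/G$, and $Z$ acts freely on such solutions. So the usual perturbation argument makes them regular for generic data close to $H_a$. This applies also to $G$-invariant data over $S^{2N+1}$; compare \cite[\S3]{GZ}.

For either kind of $E$, the generators with $x\ne0$ therefore form a complex $CF^+_*(E,a)$. We write $HF^+_*(E,a)$ for its homology. By Lemma \ref{lem:orbits}, its generators have degree at least $2\alpha-3$.

\begin{proposition}\label{prop:identify}
The invariants of $(Y_G,\xi_G)$ are defined, and
\[
CH^{S^1}_*(Y_G,\xi_G,[g])\cong\varinjlim_{N,a}HF^+_*(S^{2N+1},a),\qquad
NCH_*(Y_G,\xi_G,[g])\cong\varinjlim_aHF^+_*(S^1,a).
\]
\end{proposition}

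\begin{proof}
The right-hand sides are the positive symplectic homologies of the orbifold filling $\{\rho\le1\}/G$, defined by the complexes of \cite[\S2]{BO}. The construction applies to any $G$-invariant star-shaped $W$, with $\rho_W$ in place of $\rho$ outside $W$. Continuation cylinders between nonconstant orbits can be made regular as above, and for action reasons they do not break at the origin. So the limits are independent of $W$, as for a smooth filling.

Take $W$ strictly convex, with $\partial W/G$ nondegenerate. A contractible Reeb orbit lifts to a closed orbit on $\partial W$, whose index is at least $n+1$ \cite{HWZ}. Its degree is thus at least $2n-2\ge2$, so the invariants are defined.

Now stretch the neck along a smaller copy of $\partial W$, as in \cite[\S4.1.2]{BO} and \cite[Proposition 9.17]{CO}. Suppose that cylinders in the moduli spaces of dimension at most one keep crossing the neck. They converge to a building whose upper part is a possibly broken Floer cylinder in the symplectization, with additional negative punctures. The cited argument needs these punctures to be asymptotic to contractible Reeb orbits, and this holds here. Indeed, each puncture arises from a circle bounding a disc in the domain. Over that disc the cylinders lift to $\C^n$, so the Reeb orbit lifts to a closed orbit on $\partial W$. Each puncture therefore lowers the dimension by at least two, which contradicts regularity. For a long neck, the complexes are those defined in the symplectization.
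\end{proof}

\section{Filtered equivariant contact homology}\label{s:filtered}

\subsection{Free parameter spaces}

\begin{proposition}\label{prop:free}
Let $E$ be free. For regular data close to $H_a$ and $k<d(a)$,
\[
HF^+_k(E,a)\cong H_{k+2-2\alpha}(E/\Lambda;\Z).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:origin}, the generators with $x=0$ span a subcomplex with quotient $CF^+_*(E,a)$. This subcomplex is the Morse complex of $E/\Lambda$, shifted by $2\alpha-3$, with coefficients in the orientation line of the origin. The capping operator of the origin can be chosen complex linear and $\Lambda$-invariant, and $\Lambda$ acts complex linearly on its kernel and cokernel. So the coefficient system is trivial, and we have an exact sequence
\[
HF_k(E,a)\to HF^+_k(E,a)\to H_{k+2-2\alpha}(E/\Lambda;\Z)\to HF_{k-1}(E,a).
\]
Because $E$ is free, we may compute $HF_*(E,a)$ from any regular data of slope $a$. Use $(a\rho,i)$. Then every generator has $x=0$ and degree at least $d(a)$, so both outer groups vanish.
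\end{proof}

Freeness matters in the last step. Over $S^{2N+1}$, the continuation equation has the $Z$-fixed solution $u\equiv0$, which can have negative index and cannot be removed by an invariant perturbation.

\subsection{Descent to the link}

For every $K\ge1$ there is a closed $K$-connected manifold $F$ with a free $\Lambda$-action. For instance, embed $\Lambda$ in a unitary group and take a complex Stiefel manifold. The diagonal action on $E=S^{2N+1}\times F$ is free.

\begin{proposition}\label{prop:descent}
There are regular data over $E$, satisfying the conclusion of Lemma \ref{lem:origin}, and a chain map
\[
\varpi:CF^+_*(S^{2N+1}\times F,a)\to CF^+_*(S^{2N+1},a)
\]
that is an isomorphism on homology in degrees $k\le2\alpha-3+K$.
\end{proposition}

\begin{proof}
\emph{The data.} Fix regular data close to $H_a$ over $S^{2N+1}$, with vector field $v_1$, and pull them back to $E$. Choose a $Z$-invariant Morse--Smale gradient $w$ on $F$ by lifting one from $F/Z$. A neighborhood of a critical circle in $S^{2N+1}$ is $(\Lambda/Z)\times D$, with $v_1$ tangent to the discs $D$. Over it, $E$ is $(\Lambda\times_ZF)\times D$, and $w$ defines an invariant vector field tangent to the fibers $F$. Extend these fields to an invariant vertical field $v_2$ on $E$, and set $v=(v_1,v_2)$. This is a pseudo-gradient for $\sum j|w_j|^2$ plus a small multiple of a function extending the fiberwise Morse functions.

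A solution over $E$ now consists of a solution $(\eta_1,u)$ over $S^{2N+1}$ and a solution of the ordinary differential equation
\begin{equation}\label{eq:ode}
\dot\eta_2(s)=v_2(\eta_1(s),\eta_2(s))
\end{equation}
in $F$. In particular, the conclusion of Lemma \ref{lem:origin} is inherited.

If $\eta_1$ is constant, the two equations decouple and are both regular. If it is not, then $(\eta_1,\eta_2)$ projects to an embedded curve in $E/\Lambda$. Invariant perturbations of $v_2$, supported away from the critical circles, then produce arbitrary local perturbations of \eqref{eq:ode}. Since $(\eta_1,u)$ is regular, the Sard--Smale theorem shows that all solutions are regular for generic $v_2$.

\emph{The chain map.} The group $\Lambda$ acts freely on pairs $(e_1,x)$ with $x\ne0$. Choose a representative pair for each generator $\gamma$ of $CF^+_*(S^{2N+1},a)$. The generators over $E$ are then the symbols $\gamma\otimes y$, with $y$ a zero of the gradient field on the fiber $F$, and they have degree $|\gamma|+\ind(y)$. Orient the index zero points $y$ canonically, and define
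\[
\varpi(\gamma\otimes y)=\begin{cases}\gamma&\ind(y)=0,\\0&\ind(y)>0.\end{cases}
\]
The element $\varpi\partial(\gamma\otimes y)$ counts solutions from $\gamma\otimes y$ to $\gamma'\otimes y'$ with $\ind(y')=0$. For these, $(\eta_1,u)$ has index $1-\ind(y)$. By regularity this index is nonnegative, and it is zero only if $(\eta_1,u)$ is independent of $s$. There are three cases.
\begin{enumerate}[(i)]
\item If $\ind(y)\ge2$, there are no solutions.
\item If $\ind(y)=1$, then $(\eta_1,u)$ is independent of $s$, and $\eta_2$ is one of the two Morse trajectories descending from $y$. Their contributions cancel.
\item If $\ind(y)=0$, then $(\eta_1,u)$ has index one. For large $s$, equation \eqref{eq:ode} is the upward gradient equation, so exactly one of its solutions converges to the minimum $y$ as $s\to+\infty$. The limit $y'$ at $-\infty$ has index zero, since otherwise we would have a nontrivial regular solution of index at most zero. The linearization of \eqref{eq:ode} is invertible and preserves the canonical orientations. So each solution contributing to $\partial\gamma$ lifts exactly once, with the same sign.
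\end{enumerate}
Thus $\varpi\partial=\partial\varpi$.

\emph{The kernel.} The map $\varpi$ is onto. Filter its kernel by $|\gamma|$. The only solutions that preserve $|\gamma|$ have $(\eta_1,u)$ independent of $s$. Hence the associated graded complex is a sum, over $\gamma$, of reduced Morse complexes of $F$ shifted by $|\gamma|$. Since $F$ is $K$-connected and $|\gamma|\ge2\alpha-3$, the kernel has no homology in degrees at most $2\alpha-3+K$.
\end{proof}

\begin{corollary}\label{cor:filtered}
If $k<d(a)$, then $HF^+_k(S^1,a)\cong H_{k+2-2\alpha}(BZ;\Z)$. If also $k+2-2\alpha\le2N$, then $HF^+_k(S^{2N+1},a)\cong H_{k+2-2\alpha}(B\Lambda;\Z)$.
\end{corollary}

\begin{proof}
Take $K$ large. The proof of Proposition \ref{prop:free} applies to the data of Proposition \ref{prop:descent}, since they satisfy the conclusion of Lemma \ref{lem:origin}. Together these give
\[
HF^+_k(S^{2N+1},a)\cong H_{k+2-2\alpha}\big((S^{2N+1}\times F)/\Lambda;\Z\big).
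\]
For $N=0$ the space on the right is $F/Z$, which has the homology of $BZ$ through degree $K$. For $N\ge1$ the manifold $S^{2N+1}\times F$ is $2N$-connected, so its quotient has the homology of $B\Lambda$ through degree $2N$.
\end{proof}

\section{Direct limits and their consequences}\label{s:limits}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:limit}

We check that the direct systems in Proposition \ref{prop:identify} are eventually constant in each degree.

For slopes $a<a'$, choose $H_{a'}$ and its perturbation to agree with those of $H_a$ on a ball large enough that $f_a'=a$ near its boundary. The additional orbits have larger action. By the maximum principle, $CF^+_*(S^{2N+1},a)$ is a subcomplex of $CF^+_*(S^{2N+1},a')$, and the continuation map is the inclusion. By Lemma \ref{lem:orbits}, the quotient is generated in degrees at least $d(a)$.

Likewise, extending the data from $S^{2N+1}$ to $S^{2N+3}$ gives an inclusion of complexes. Its quotient is generated in degrees at least $2\alpha+2N-1$.

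So in a fixed degree, all maps of the direct system are isomorphisms once $a$ and $N$ are large. The same holds for the system with $N=0$. Corollary \ref{cor:filtered} now gives the first two isomorphisms of Theorem \ref{thm:main}.

The groups $HH_*(\Z[G])$ and $HC_*(\Z[G])$ are the homology and the $S^1$-equivariant homology of the free loop space of $BG$; see \cite{Bu} and \cite[Chapter 7]{Lo}. The component $[g]$ of this loop space is the quotient by $Z$ of the space of $g$-twisted loops in $EG$. That space is contractible, $\Lambda$ acts on it, and $Z$ acts freely. So the component is a model for $BZ$, and its Borel construction is a model for $B\Lambda$. \qed

\subsection{Torsion}

\begin{proof}[Proof of Corollary \ref{cor:structure}]
(a) Since $Z_g$ acts freely on a sphere, its Sylow subgroups are cyclic or generalized quaternion. It follows that $H_{2j}(BZ_g;\Z)=0$ for $j>0$; see \cite[\S VI.9]{Br}. Consider the spectral sequence of $BZ_g\to B\Lambda_g\to BS^1$. The only nonzero term of total degree $2j$ is $H_{2j}(BS^1)=\Z$, and all terms of odd total degree are finite. This proves (a).

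(b) The identity component of $\Lambda_g$ is a circle of index $[Z_g:\langle g\rangle]$. By transfer, this index annihilates $H_{\mathrm{odd}}(B\Lambda_g)$. On the other hand $\Lambda_1=G\times S^1$, so $H_{2n-1}(B\Lambda_1)$ contains $H_{2n-1}(BG)\cong\Z/|G|$.

(c) Here $G$ is the binary icosahedral group. Its odd homology is $\Z/120$ in degrees $4i+3$ and is zero otherwise. So the class of the identity contributes $H_{2j-1}(BG\times BS^1)=(\Z/120)^{\lfloor j/2\rfloor}$.

A noncentral $g$ has cyclic centralizer, so $\Lambda_g\cong S^1\times Z_g/\langle g\rangle$. The second factor is $\Z/2$ for the three classes of order $3$ or $5$, and is trivial for the others. These classes contribute $(\Z/2)^{3(j+1)}$.

Finally, $[h,\tau]\mapsto e^{i\pi\tau}h$ identifies $\Lambda_{-1}$ with $G\cdot\U(1)\subset\U(2)$. The fiber of $B\Lambda_{-1}\to B\U(2)$ is the homology sphere $S^3/G$. Its Euler class $e\in H^4(B\U(2))$ vanishes on the center of $\U(2)$, so it is a multiple of $c_1^2-4c_2$. Over $B\SU(2)$ the total space is $BG$, so $e$ restricts to $\pm120c_2$. The Gysin sequence gives
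\[
H^*(B\Lambda_{-1};\Z)\cong\Z[c_1,c_2]\big/\big(30(c_1^2-4c_2)\big).
\]
The torsion in degree $2j+2$ is $(\Z/30)^{\lceil j/2\rceil}$, and this is $H_{2j+1}(B\Lambda_{-1})$.
\end{proof}

\subsection{Classification of the links}

The arithmetic in the following proof is the same as in the terminal lemma of Morrison and Stevens \cite{MS}.

\begin{proof}[Proof of Theorem \ref{thm:class}]
Conjugate groups clearly give contactomorphic links. Conversely, a contactomorphism lifts to a diffeomorphism of $S^{2n-1}$ that is equivariant for an isomorphism $\phi:G\to G'$. It preserves the lowest nonzero degree of contact homology in each class. By Theorem \ref{thm:main}, $\alpha(\phi(g))=\alpha(g)$ for all $g$.

Let $g$ have order $q\ge2$, and put $\zeta=e^{2\pi i/q}$. By freeness, the eigenvalues of $g$ and $\phi(g)$ are primitive $q$th roots of unity. For $b\in(\Z/q)^\times$, let $\Delta(b)$ be the multiplicity of $\zeta^b$ for $g$ minus its multiplicity for $\phi(g)$.

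By the theorem of Franz and de Rham \cite[\S12]{Mi}, smoothly conjugate free linear actions of a cyclic group on a sphere are isomorphic as real representations. Hence $\Delta(-b)=-\Delta(b)$. The equalities $\alpha(g^k)=\alpha(\phi(g)^k)$ give
\[
\sum_b\Delta(b)\{kb/q\}=0\qquad\text{for all }k\in\Z,
\]
where braces denote the fractional part. Multiply by $\zeta^{kc}$ for a unit $c$, and sum over $k$ modulo $q$. Writing $\bar b$ for the inverse of $b$, we get $\sum_b\Delta(b)/(\zeta^{c\bar b}-1)=0$. The imaginary part gives $\sum_b\Delta(b)\cot(\pi c\bar b/q)=0$.

Now multiply by $\chi(c)$, for an odd Dirichlet character $\chi$ modulo $q$, and sum over $c$:
\[
0=\Big(\sum_b\Delta(b)\chi(b)\Big)\sum_c\chi(c)\cot\frac{\pi c}q
=\Big(\sum_b\Delta(b)\chi(b)\Big)\frac{2q}\pi L(1,\chi).
\]
Since $L(1,\chi)\ne0$, the odd function $\Delta$ is orthogonal to all odd characters. So $\Delta=0$. Thus the inclusion of $G$ and the representation $\phi$ have the same character, and are unitarily equivalent.
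\end{proof}

\section{Reeb flows with finitely many orbits}\label{s:dynamics}

Suppose, for a contradiction, that $G$ is not cyclic and that some contact form on $(Y_G,\xi_G)$ has finitely many simple closed orbits. Let $W\subset\C^n$ be the corresponding $G$-invariant star-shaped domain. Then $\partial W$ also has a finite number $\ell$ of simple closed orbits. Let $\cS$ be the set of periods of all closed orbits on $\partial W$, and let $T_0=\min\cS$. The set $\cS$ is discrete, and is closed under multiplication by positive integers. All action levels below are positive and lie outside $\cS$.

From now on loops are untwisted, and we grade by the Conley--Zehnder index.

\subsection{Uniform bounds}

Let $SH^t(W;\F)$ be the symplectic homology below action $t$, over a field $\F$.

\begin{lemma}\label{lem:bounds}
There are a number $\beta>0$ and an integer $M_0$, depending only on $W$, such that for every field $\F$:
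\begin{enumerate}[(a)]
\item the map $SH^t(W;\F)\to SH^{t'}(W;\F)$ is zero whenever $t'-t>\beta$;
\item $\dim SH^t(W;\F)\le M_0$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the uniform vanishing theorem of \cite{GS}. The constant does not depend on $\F$: the unit dies once the action exceeds the capacity of a ball containing $W$, and the product respects the filtration.

Part (b) is \cite[Theorem C]{CGG2}, except that we need a bound independent of $\F$. We therefore recall the argument. By (a) and the exact sequences of action windows, $\dim SH^t$ is at most one plus the total dimension of the local symplectic homologies of the orbits with period in $[t-\beta,t]$. There are at most $\ell(1+\beta/T_0)$ such orbits.

Consider an iterate $x^k$ of a simple orbit with return map $\varphi$. By McLean \cite[\S3]{Mc}, its local symplectic homology has dimension at most twice that of the local Floer homology $HF(\varphi^k)$. Let $k_0$ be the least common multiple of the orders of those eigenvalues of $d\varphi$ that are $k$th roots of unity. By Ginzburg and G\"urel \cite[Theorem 1.1]{GG}, $HF(\varphi^k)\cong HF(\varphi^{k_0})$ up to a shift. Both results hold over any field. Only finitely many $k_0$ occur. For each of them, $\dim HF(\varphi^{k_0})$ is at most the number of fixed points of one chosen nondegenerate perturbation, whatever the field.
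\end{proof}

\subsection{An invariant of representations}

The next lemma is a modular form of the fact that a noncyclic group has Artin exponent greater than one \cite{La}. Since $W$ is invariant under every subgroup of $G$, we may assume that all proper subgroups of $G$ are cyclic.

\begin{lemma}\label{lem:nu}
There are a prime $r$ and infinitely many primes $p$ with the following property. There is an additive function $\nu$ from finite-dimensional $\F_p[G]$-modules to $\Z/r$ that equals $1$ on the trivial module and vanishes on every module induced from a cyclic subgroup.
\end{lemma}

\begin{proof}
By Miller and Moreno \cite{MM}, there are two cases. In the first, $G$ is an $r$-group for a prime $r$. Then every cyclic subgroup has index divisible by $r$, and we let $\nu$ be the dimension modulo $r$.

In the second, $G=\langle c\rangle\rtimes\Z/r^e$, where $c$ has odd prime order $q\ne r$ and the centralizer of $c$ has index $r$. By Dirichlet's theorem, infinitely many primes $p$ are primitive roots modulo $q$. For such $p$ the algebra $\F_p[\langle c\rangle]$ is the sum of two simple modules: the trivial one, and one of dimension $q-1$. Let $\nu(U)$ be the multiplicity of the first in $U|_{\langle c\rangle}$ minus that of the second, modulo $r$.

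Let $U$ be induced from a module $U_0$ over a cyclic subgroup $C$. If $c\notin C$, then $\langle c\rangle$ acts freely on $G/C$. So $U|_{\langle c\rangle}$ is free and $\nu(U)=0$. If $c\in C$, then $C$ centralizes $c$, so $r$ divides $[G:C]$. In this case $U|_{\langle c\rangle}$ is a sum of $[G:C]$ twists of $U_0|_{\langle c\rangle}$ by automorphisms of $\langle c\rangle$. Automorphisms fix both simple modules, so again $\nu(U)=0$.
\end{proof}

Put $\delta=T_0/(\ell+1)$. Fix an odd prime $p$ as in Lemma \ref{lem:nu}, so large that
\begin{equation}\label{eq:p}
p\delta>(M_0+1)\beta,
\end{equation}
and let $\F=\F_p$.

\subsection{Smith theory with a group action}

Choose a $G$-invariant Hamiltonian $H$ as follows. On $W$ it is $C^2$-small, with the origin as its only critical point, and near the origin it is a positive multiple of $\rho$. Outside $W$ it is a convex function of $\rho_W$, with final slope larger than all the levels considered below. Action windows for $H$ correspond to windows $I=(t,t')$ of periods. Let $CF_I$ be the dual of the Floer complex of a small perturbation of $H$ in this window, and let $V_I$ be its cohomology. We allow $t=-\infty$, and abbreviate $V_{(-\infty,t)}$ to $V_t$. Thus $V_t$ is dual to $SH^t(W;\F)$.

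The time-one map of $H$ is the $p$th power of that of $H/p$. Dividing an action window by $p$ and passing to $H/p$ replaces $I$ by $I/p$. Let $R=\F[\uu]\langle\vartheta\rangle=H^*(\Z/p;\F)$, where $\uu$ has degree $2$ and $\vartheta$ has degree $1$. We use the following results of Shelukhin and Zhao \cite{SZ}, which extend those of Seidel \cite{Se}.\footnote{To work with a compactly supported map, one may flatten $H$ far out. The additional orbits then have very negative action and lie outside all our windows. No completion in $\uu$ is needed, since our complexes are $\Z$-graded and finitely generated.}

\begin{enumerate}[(S1)]
\item The $\Z/p$-equivariant Floer cohomology $\B_I$ is computed by an $\F[\uu]$-linear differential on $CF_I\otimes R$. This is the Floer differential plus terms that raise the degree in $R$. So there are a spectral sequence $V_I\otimes R\Rightarrow\B_I$ and a natural map $\B_I\to V_I$.
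\item For $I=(t,t')$ there is an exact sequence $\B^j_I\to\B^j_{t'}\to\B^j_t\to\B^{j+1}_I$ of $\F[\uu]$-modules, compatible with the one for $V$.
\item The rank of $\B_I$ over $\F[\uu]$ is $2\dim V_{I/p}$. This is their main theorem.
\end{enumerate}

\begin{lemma}\label{lem:induced}
The group $G$ acts on $V_I$ and $\B_I$, compatibly with (S1) and (S2). If $I=(t,t')$ has $t>0$ and contains exactly one period, then $\nu(V_I^j)=\nu(\B_I^j)=0$ for all $j$. For every $t>0$,
\begin{equation}\label{eq:euler}
\sum_j(-1)^j\nu(V_t^j)=(-1)^n .
\end{equation}
\end{lemma}

\begin{proof}
The construction uses a $1/p$-periodic perturbation of $H$ and almost complex structures parametrized by $S^\infty$. Since $G$ acts freely away from the origin, we can choose these $G$-invariant and regular, as in Section \ref{ss:complexes}. Then $G$ acts on all the complexes.

Suppose that $I$ contains the single period $T$. The generators lie near finitely many disjoint circles, one for each closed Reeb orbit of period $T$. Their action differences tend to zero with the size of the perturbation. A solution joining two different circles has energy bounded below independently of the perturbation. Otherwise, as in Lemma \ref{lem:origin}, a limit would be an orbit of $H$ of the same action, passing through a point on none of the circles. (A given degree involves only a compact part of $S^\infty$.) So for a small perturbation the complexes split as direct sums over the circles, and $G$ permutes the summands.

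The stabilizer of a circle acts on it freely and commutes with the flow, so it is cyclic. Hence $V_I^j$ and $\B_I^j$ are sums of modules induced from cyclic subgroups, and $\nu$ vanishes on them.

For $0<t<T_0$, the module $V_t$ is generated by the origin in degree $n$. It is trivial because $G$ is unitary. So \eqref{eq:euler} holds for these $t$. By the exact sequence and the vanishing just proved, its left side does not change when $t$ crosses a period.
\end{proof}

\subsection{Proof of Theorem \ref{thm:infinite}}

\emph{Step 1: an interval on which the Smith inequality is an equality.} Put $D(t)=\dim V_t$. By (S1) and (S3),
\[
2D(t/p)=\rank\B_t\le2D(t).
\]
By Lemma \ref{lem:bounds}, $D$ attains a maximum $M\le M_0$, and it does so on an open interval $J_0$ disjoint from $\cS$. By the inequality, $D=M$ on $p^iJ_0\setminus\cS$ for all $i\ge0$.

Choose $i$ so that $p^iJ_0$ is longer than $T_0$. An open interval of length $T_0$ contains at most $\ell$ periods. So $p^iJ_0$ contains an open interval $J_1$ of length $\delta$ that is disjoint from $\cS$. Let $J=pJ_1$. It has length $p\delta$, and
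\[
D(t)=D(t/p)=M\qquad\text{for all }t\in J\setminus\cS .
\]

\emph{Step 2: degeneration.} Let $t\in J\setminus\cS$. The first page $V_t\otimes R$ of the spectral sequence is free of rank $2M$ over $\F[\uu]$, and $\B_t$ also has rank $2M$. A first nonzero differential would have image in a free module, and so would lower the rank. Hence all differentials vanish.

It follows that $\B_t$ has no $\uu$-torsion and that $\B_t\to V_t$ is onto. Since $R$ is one-dimensional in each nonnegative degree, $\B^j_t$ has a $G$-invariant filtration with quotients $V^i_t$, $i\le j$. In particular,
\begin{equation}\label{eq:degenerate}
\dim\B_t^j\le M_0,\qquad\nu(V_t^j)=\nu(\B_t^j)-\nu(\B_t^{j-1}).
\end{equation}

\emph{Step 3: a degree that persists.} Let $t<t'$ lie in $J\setminus\cS$, and put $I=(t,t')$. The interval $I/p\subset J_1$ contains no period, so $\B_I$ is torsion by (S3). By Step 2, the map $\B_I\to\B_{t'}$ is zero. Thus (S2) gives short exact sequences
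\begin{equation}\label{eq:ses}
0\to\B^j_{t'}\to\B^j_t\to\B^{j+1}_I\to0 .
\end{equation}
Apply this across one period at a time. By Lemma \ref{lem:induced}, $\nu(\B_t^j)$ is independent of $t\in J\setminus\cS$. By \eqref{eq:degenerate}, so is $\nu(V_t^j)$. By \eqref{eq:euler}, this constant is nonzero for some $j$. For that $j$,
\[
V_t^j\ne0\qquad\text{for all }t\in J\setminus\cS .
\]

\emph{Step 4: the contradiction.} By \eqref{eq:p}, we can choose $t_0<t_1<\dots<t_{M_0+1}$ in $J\setminus\cS$ with gaps larger than $\beta$. By \eqref{eq:ses}, $\B^j_{t_{i+1}}$ injects into $\B^j_{t_i}$. The composite
\[
\B^j_{t_{i+1}}\to\B^j_{t_i}\to V^j_{t_i}
\]
factors through $V^j_{t_{i+1}}\to V^j_{t_i}$, which is zero by Lemma \ref{lem:bounds}(a). But $\B^j_{t_i}\to V^j_{t_i}$ is onto a nonzero space. Hence $\dim\B^j_{t_{i+1}}<\dim\B^j_{t_i}$ for $i=0,\dots,M_0$. This is impossible, since $\dim\B^j_{t_0}\le M_0$. \qed

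\end{document}
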